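# The surface term in Lifshitz tails and in the Donsker–Varadhan asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Bernoulli–Anderson model and for Bernoulli obstacles on $\mathbb Z^d$, $d\ge2$, we prove that the Lifshitz tail has a second term, of exactly surface order and with a strictly positive coefficient. The same constant gives the second term in the Donsker–Varadhan theorem on the range of a random walk, and in the almost sure asymptotics of the ground state energy.

## 1. Introduction

Let $d\ge2$ and $v_0>0$. Let $V(x)$, $x\in\mathbb Z^d$, be i.i.d. with values in $\{0\}\cup[v_0,\infty]$, and suppose $\mathbb P(V(0)=0)=e^{-\nu}\in(0,1)$. Consider $-\Delta+V$, where $\Delta f(x)=\sum_{x'\sim x}(f(x')-f(x))$. Sites with $V=\infty$ carry a Dirichlet condition.

Let $\mathcal N$ be the integrated density of states, and let $\lambda_m$ be the lowest Dirichlet eigenvalue in $\Lambda_m=[-m,m]^d\cap\mathbb Z^d$. Let $\omega_d$ and $\mu$ be the volume and the first Dirichlet eigenvalue of the unit ball of $\mathbb R^d$. Put
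$$I(t)=\min_{r>0}\big(\mu t r^{-2}+\nu\omega_dr^d\big),\qquad R_t=\Big(\frac{2\mu t}{d\nu\omega_d}\Big)^{1/(d+2)} .$$
The minimum is attained at $r=R_t$.

### Previous results

Let $\mathcal R_N$ be the range of an $N$-step simple random walk, and let $t=N/2d$. Donsker and Varadhan [DV] proved that $\log \mathbf E e^{-\nu|\mathcal R_N|}\sim-I(t)$. The corresponding leading terms for $\mathcal N$ and $\lambda_m$ are also known [A, BK].

The known error bounds have the form
$$-CR_t^{d-1}\le \log \mathbf E e^{-\nu|\mathcal R_N|}+I(t)\le R_t^{d-c}.$$
The lower bound is due to Bolthausen [B]. Upper bounds with a power saving come from [B] for $d=2$, from Sznitman's enlargement of obstacles [S], and from Berestycki and Cerf [BC] for $d\ge3$. Ding, Fukushima, Sun and Xu [DFSX1] showed that the penalised range has a boundary of size at most $R_t^{d-1}(\log R_t)^C$. In [DFSX2, §2] they point to the lack of information on the error term as an obstacle.

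A correction of surface order was predicted by non-rigorous instanton computations [L, N]. To our knowledge, the existence of a second term has not been proved in any dimension $d\ge2$.

### New results

Write $\varepsilon_R=(\log R)^{-1/24}$.

**Theorem 1.** There is a finite constant $\kappa$, depending only on $d$ and the law of $V(0)$, such that for every $q\ge2$, uniformly in $2R\le m\le R^q$,
$$\log\mathbb P(\lambda_m\le\mu R^{-2})=-\nu\omega_dR^d+\big(\kappa+O(\varepsilon_R)\big)R^{d-1}\qquad(R\to\infty).\tag{1}$$
Moreover,
$$\kappa\ge\frac\nu6\int_{S^{d-1}}\sum_{i=1}^d|\theta_i|^3\,d\theta>0.\tag{2}$$

**Theorem 2.** With the same $\kappa$:

(a) $\log\mathcal N(\mu R^{-2})$ has the expansion (1).

(b) The annealed survival probability $\mathcal Z(t)=\mathbb E\sum_xe^{t(\Delta-V)}(0,x)$ satisfies
$$\log\mathcal Z(t)=-I(t)+\big(\kappa+O(\varepsilon_t)\big)R_t^{d-1}.$$

(c) Take $V\in\{0,\infty\}$ and $t=N/2d$. Then $\log\mathbf Ee^{-\nu|\mathcal R_N|}$ has the expansion in (b). Its second term is therefore a positive constant times $N^{(d-1)/(d+2)}$.

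(d) Almost surely,
$$\sqrt{\mu/\lambda_m}-\Big(\frac{d\log m}{\nu\omega_d}\Big)^{1/d}\longrightarrow\frac{\kappa}{d\nu\omega_d}.$$

The constant $\kappa$ is the limit of the finite-volume quantities (5) below. We do not claim a closed formula for it.

### Method

The starting point is the idea of Berestycki and Cerf [BC]. One stays in the whole space, coarse-grains at small entropy cost, interpolates and truncates the profile, and applies the quantitative Faber–Krahn inequality.

In [BC] the part removed by truncation is an error term. Here we keep it, because it carries the surface free energy. We rewrite it by completing a square, as in the Modica–Mortola theory of phase transitions. We then cut it into independent flat cells, at a scale chosen by De Giorgi's slicing argument. The cells can be reassembled on a sphere of a different radius, and this gives a Cauchy criterion for the surface coefficient.

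## 2. Conventions and tools

Constants $c,C$ may depend on $d$, $q$ and the law of $V(0)$. Throughout, $R$ is large and
$$a=\sqrt\nu,\quad h=R^{1/4},\quad L=\lfloor R^{1/(100d)}\rfloor,\quad\delta=L^{-4},$$
$$\beta=\frac1{10d},\quad T_0=L^{1-\beta},\quad M=\big\lceil e^{(\log R)^{1/8}}\big\rceil .$$
Thus $M$ exceeds every power of $\log R$, while $M=L^{o(1)}$.

For $S\subset\mathbb Z^d$, let $\bar S=S+[-\frac12,\frac12]^d$. Let $N(x)$ be the set of sites within sup-distance $1$ of $x$. Put
$$\mathcal E(u)=\sum_{\text{edges }xx'}(u(x)-u(x'))^2,\qquad\mathcal E_V(u)=\mathcal E(u)+\sum Vu^2,$$
with $\infty\cdot0=0$.

We identify a lattice function with its piecewise affine interpolant on the Kuhn triangulation. This triangulation divides each unit lattice cube into $d!$ simplices according to the order of the coordinates. Then
$$\int|\nabla u|^2=\mathcal E(u),\qquad0\le\sum u^2-\int u^2\le C\mathcal E(u).\tag{3}$$
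Indeed, on a simplex each partial derivative is a difference along one lattice edge, and each edge lies in $d!$ simplices of volume $1/d!$. The second quantity in (3) is the integral of the barycentric variance of the vertex values. In integrals and level sets, truncations are applied to the interpolant. In $\mathcal E$ and in sums, they are applied to the lattice values.

We use three standard results.

**(T1) Faber–Krahn.** For $0\le g\in H^1(\mathbb R^d)$,
$$J(g):=\int|\nabla g|^2+\nu|\{g>0\}|\ge I\Big(\int g^2\Big).$$
Suppose an open set $\Omega$ has the volume of a ball of radius $r$, and first eigenvalue at most $(1+s)\mu r^{-2}$. Then $|\Omega\triangle B(z,r)|\le C\sqrt s\,r^d$ for some $z$ [BDV].

**(T2) Sobolev–Poincaré.** Let $F$ be convex, with inradius and diameter comparable to $r$. For $2\le p\le2+2/d$,
$$\Big(r^{-d}\int_F|w-\bar w|^p\Big)^{2/p}\le Cr^{2-d}\int_F|\nabla w|^2 .$$
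Here $\bar w$ is the mean of $w$, or any number such that $\{w\ge\bar w\}$ and $\{w\le\bar w\}$ both have measure at least $cr^d$.

**(T3) Mean value inequality.** If $g\ge0$ and $\Delta g\ge-r^{-2}$ on the lattice cube of radius $r$ about $x$, then $g(x)\le C+Cr^{-d}\sum g$, with the sum over that cube. To see this, add a quadratic to make $g$ subharmonic, use that exit distributions from the centres of lattice balls are $O(r^{1-d})$ [LL, Ch. 6], and average over radii.

Finally, let $t$ satisfy $R_t=R$, and let $E=\mu R^{-2}$. Let $\phi\ge0$ be the first eigenfunction of $B=B(0,R)$, normalised by $\int\phi^2=t$. Then
$$I(t)=Et+\nu|B|,\quad I'(t)=E,\quad|\nabla\phi|=a\text{ on }\partial B,\quad E\int\phi=a|\partial B| .\tag{4}$$
The third identity follows from Rellich's formula $R\int_{\partial B}|\nabla\phi|^2=2Et$, and the fourth from the divergence theorem.

## 3. The cell problem

**Patches.** For $e\in\{\pm e_1,\dots,\pm e_d\}$, the face $\{\theta\in S^{d-1}:-\theta\cdot e=|\theta|_\infty\}$ is a graph over a region of $e^\perp$. When working on this face we call $e$ vertical, rename it $e_d$, and write $x=(y,x_d)$.

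Tile $e^\perp$ by cubes of side $\delta$. Keep the tiles that lie in the region, at distance at least $\delta$ from its boundary. A *patch* $\Theta$ is the part of the face over such a tile. Let $\theta\in\Theta$ lie over the centre of the tile, and put
$$\xi=\xi_\Theta=-a\theta,\qquad\alpha(\Theta)=\delta^{d-1}a/\xi_d .$$
Then $\xi_d\ge a/\sqrt d$ and $\sum_\Theta\alpha(\Theta)=d\omega_d+O(\delta)$. Patches on different faces are at distance at least $\delta$.

**Cells.** Let $\pi$ be an affine function with gradient $\xi$. A *base* of side $n$ is a cube of $n^{d-1}$ points in $\mathbb Z^{d-1}$. The *cell* associated with $\pi$ and a base, and its area, are
$$Q=\{x\in\mathbb Z^d:y\in\text{base},\ |\pi(x)|\le n\},\qquad\alpha(Q)=n^{d-1}a/\xi_d .$$
For finite $S\subset\mathbb Z^d$, put
$$G_0(u;S)=\int_{\bar S}\big(|\nabla u|^2-2\xi\cdot\nabla u\big),\qquad G(u;S)=G_0(u;S)+\sum_SVu^2 .$$
Note that $G_0(u;S)=\int_{\bar S}|\nabla u-\xi|^2-\nu|S|$.

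A lattice function $u\ge0$ is *admissible* for $Q$ if $u=\pi_+$ at all sites within sup-distance $2$ of $\mathbb Z^d\setminus Q$. Let $H_Q$ be the minimum of $G(u;Q)$ over admissible $u$. The term $\int\xi\cdot\nabla u$ is the same for all of them. Truncation therefore shows that some minimiser satisfies $u\le n$ on $Q$.

Define
$$\tau_\Theta=\max_{\sqrt L\le n\le L}\ \inf_Q\frac{\log\mathbb Ee^{-H_Q}}{\alpha(Q)},\qquad\kappa_R=\sum_\Theta\alpha(\Theta)\,\tau_\Theta,\tag{5}$$
where the infimum is over cells of side $n$ and gradient $\xi_\Theta$. We have
$$-C\le\tau_\Theta\le CL.\tag{6}$$
The upper bound follows from $H_Q\ge-\nu|Q|$. For the lower bound, take $u=\pi_+$ and require $V=0$ on $Q\cap\{\pi>0\}$.

**Proposition 3.** For large $R$ and all $\rho\ge\sqrt R$,
$$\log\mathbb P(\lambda_{2\rho}\le\mu\rho^{-2})\ge-\nu\omega_d\rho^d+(\kappa_R-\varepsilon_R)\rho^{d-1}.$$

**Proposition 4.** For $q\ge2$ and large $R$,
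$$\log\mathbb P(\lambda_{R^q}\le\mu R^{-2})\le-\nu\omega_dR^d+\big(\kappa_R+C\varepsilon_R(1+|\kappa_R|)\big)R^{d-1}.$$

**Proof of (1) from the propositions.** By (6), there is $C_0$ such that $\kappa_R+C_0\ge1$ for all large $R$. Apply Proposition 4 at radius $\rho$ and compare with Proposition 3. This gives
$$\kappa_R+C_0\le(1+C\varepsilon_R)(\kappa_\rho+C_0)\qquad(\rho\ge\sqrt R).$$
For $R\le\rho\le R^2$ we may also exchange $R$ and $\rho$. Hence $\log(\kappa_\rho+C_0)$ oscillates by at most $C\varepsilon_R$ on $[R,R^2]$.

The numbers $\varepsilon_{R^{2^k}}=2^{-k/24}\varepsilon_R$ are summable in $k$. So $\kappa_R$ has a finite limit $\kappa$, and $\kappa_R=\kappa+O(\varepsilon_R)$. Now (1) follows from the propositions and the monotonicity of $\lambda_m$. ∎

## 4. The lower bound: proof of Proposition 3

In this section $B=B(0,\rho)$ and $E=\mu\rho^{-2}$. Note that $\rho\ge L^{50d}$. Let $\psi$ be the radial solution of the Helmholtz equation on $\mathbb R^d$ that extends the first eigenfunction of $B$, normalised so that $|\nabla\psi|=a$ on $\partial B$. Its second derivatives are $O(1/\rho)$.

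**Placing the cells.** For each patch, take $n$ attaining the maximum in (5). Pack its tile, dilated by $\rho$, with disjoint bases of side $n$. A fraction $O(L/(\delta\rho))$ of the tile remains uncovered.

Over each base place the cell with $\pi(x)=\xi\cdot(x-x^0)$, where $x^0\in\rho\Theta$ lies over the centre of the base. On and near this cell,
$$|\nabla\psi-\xi|\le C\delta,\qquad|\psi-\pi|\le C\delta L.\tag{7}$$
The cells are disjoint. Let $U$ be their union, and let $H=\sum_QH_Q$. By independence and (6),
$$H\ge-CL\rho^{d-1},\qquad\log\mathbb Ee^{-H}\ge(\kappa_R-L^{-2})\rho^{d-1}.$$
Since $\mathbb Ee^{-H}=\int e^{-\vartheta}\,\mathbb P(H\le\vartheta)\,d\vartheta$ and $\kappa_R\ge-C$, there is $\vartheta$ with $|\vartheta|\le CL\rho^{d-1}$ such that
$$\log\mathbb P(H\le\vartheta)\ge\vartheta+(\kappa_R-2L^{-2})\rho^{d-1}.\tag{8}$$

**A family of trial functions.** We adjust the volume by moving a small cap. Let $0\le\chi\le1$ be a smooth function supported in the ball of radius $\delta\rho/2$ about $\rho(1,\dots,1)/\sqrt d$. Take it equal to $1$ on the concentric ball of half that radius, with $|\nabla\chi|\le C/(\delta\rho)$. Its support is far from all cells.

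For integers $|s|\le L^{4d}$, put
$$O_s=\{x:|x|<\rho+L^{5d},\ \psi+s\chi>0\},\qquad W_s=(O_s\cap\mathbb Z^d)\setminus U .$$
Let $u$ equal the cell minimiser on each cell, $\psi+s\chi$ on $W_s$, and $0$ at all other sites. Suppose that $V=0$ on $W_s$ and that $H<\infty$.

We have $\int\nabla\psi\cdot\nabla u=E\int\psi u$. Also $2\psi u-u^2\le\psi^21_B$, because $\psi<0$ just outside $B$. With (3), this gives
$$\mathcal E_V(u)-E\sum u^2\le\int\big(|\nabla u|^2-2\nabla\psi\cdot\nabla u\big)+\sum_UVu^2+\int_B|\nabla\psi|^2 .$$
Split the first integral into unit cubes centred at sites.

- The cells, together with the potential term, contribute $H+O(\delta L^2\rho^{d-1})$. This uses (7) and the bound $0\le u\le L$ on cells.
- Outside $U$ there are $O(\delta\rho^{d-1})$ sites within bounded distance of $\partial O_s$. Each contributes $O(1)$.
- At the remaining sites of $W_s$, write the integrand as $|\nabla(u-\psi)|^2-|\nabla\psi|^2$. The quantity $|\nabla(u-\psi)|$ is $O(1/\rho)$, plus $O(|s|/(\delta\rho))$ near the support of $\chi$, plus $O(\delta L)$ next to a cell. Its square has integral $O(L^{-2}\rho^{d-1})$.
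- All other sites contribute $0$.

The set $B\triangle\bar W_s$ lies within $CL^{4d}$ of $\partial B$, where $|\nabla\psi|^2=\nu+O(L^{4d}/\rho)$. Consequently
$$\mathcal E_V(u)-E\sum u^2\le H+\nu|B|-\nu|W_s|+C_1L^{-2}\rho^{d-1}.\tag{9}$$

**Choosing $s$.** We have $|W_0|=|B|+O(L\rho^{d-1})$. The sequence $|W_s|$ is nondecreasing, with increments at most $C(\delta\rho)^{d-1}$. At $s=\pm L^{4d}$ it differs from $|W_0|$ by at least $cL^{4d}(\delta\rho)^{d-1}=cL^4\rho^{d-1}$. So there is a deterministic $s$ with
$$0\le\nu|W_s|-\nu|B|-\vartheta-C_1L^{-2}\rho^{d-1}\le C\delta\rho^{d-1}.$$

The events $\{H\le\vartheta\}$ and $\{V=0\text{ on }W_s\}$ are independent. By (9), together they imply $\lambda_{2\rho}\le E$. By (8), their intersection has log-probability at least $-\nu|B|+(\kappa_R-CL^{-2})\rho^{d-1}$. ∎

## 5. The upper bound: truncation

Sections 5–8 prove Proposition 4. We use the notation of (4), and put $\Lambda=\Lambda_{R^q}$. On the event $\{\lambda_{R^q}\le E\}$, let $f\ge0$ be a ground state, extended by zero, with $\sum f^2=t$. Then
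$$\mathcal E_V(f)\le Et\le CR^d,\qquad\Delta f\ge-Ef\ \text{ on }\mathbb Z^d .$$
Let $\Omega_s=\{x\in\mathbb R^d:f(x)>s\}$.

### Coarse graining

Partition $\mathbb Z^d$ into blocks of side $b$. Call a block *clear* if it lies in $\Lambda$ and $V=0$ on it. Let $A$ be the union of the clear blocks. Let $A^\circ$ be the union of those clear blocks whose $3^d-1$ neighbours are also clear.

A finite union of blocks is determined by its edge boundary. So there are at most $e^{Cn\log R}$ possible sets $A$ for which $A\setminus A^\circ$ consists of $n$ blocks. Each occurs with probability at most $e^{-\nu|A|}$.

Suppose $b^d\ge C_2\log R$, with $C_2$ large. Then $\sum_{n\ge0}e^{Cn\log R-\nu nb^d/2}\le2$. Hence
$$|A^\circ|+\tfrac12|A\setminus A^\circ|\le|B|+R^{d-1}\sqrt{\log R}\tag{10}$$
fails with probability at most $2\exp(-\nu|B|-\nu R^{d-1}\sqrt{\log R})$. This is negligible for Proposition 4, since $\kappa_R\ge-C$.

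From now on assume (10) for both
$$b_0=\lceil(C_2\log R)^{1/d}\rceil\quad\text{and}\quad b_1=\lceil\log^4R\rceil .$$
Put $k_b=C_3b^{(d+1)/2}$, with $C_3$ large. For both values of $b$ we have $k_b\ge\sqrt{\log R}$.

**Lemma 5.** For $b\in\{b_0,b_1\}$ and $k_b\le s\le h$,
$$\mathcal E_V(f\wedge s)+|A\setminus A^\circ|+\big||\Omega_s|-|B|\big|\le CsR^{d-1},\tag{11}$$
$$|\Omega_s\setminus\bar A|\le Cb^{d+1}s^{-1}R^{d-1}.\tag{12}$$

*Proof.* A site within bounded distance of $\mathbb Z^d\setminus A^\circ$ is joined by a path of length at most $Cb$ to a site that lies outside $\Lambda$ or has $V\ge v_0$. Each edge is used by at most $Cb^d$ such paths. By Cauchy–Schwarz, for $u$ supported in $\Lambda$,
$$\sum_{x:\ \operatorname{dist}_\infty(x,\mathbb Z^d\setminus A^\circ)\le2}u(x)^2\le Cb^{d+1}\mathcal E_V(u).\tag{13}$$

Let $g_s=(f-s)_+$ be the truncated interpolant. Use (3), use (13) outside $A^\circ$, and use $f^2-g_s^2\le2sg_s+s^2$ inside $A^\circ$. Since $|A|\le CR^d$, we get
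$$t-\int g_s^2\le2s\int_{\overline{A^\circ}}g_s+Cs^2R^d\le CsR^{d+1}.\tag{14}$$

Let $g_s'\ge g_s$ be the interpolant of the lattice function $(f-s)_+$. By (T1) and (14),
$$\min\{J(g_s),J(g_s')\}\ge Et+\nu|B|-CsR^{d-1}.\tag{15}$$
On the other hand, $\int|\nabla g_s'|^2\le Et-\mathcal E_V(f\wedge s)$. Applying (13) to $f\wedge s$ gives
$$\big|\{g_s'>0\}\setminus\overline{A^\circ}\big|\le Cb^{d+1}s^{-2}\mathcal E_V(f\wedge s).\tag{16}$$
For $C_3$ large, it follows that
$$J(g_s')\le Et+\nu|A^\circ|-\tfrac12\mathcal E_V(f\wedge s).$$

Together with (10) and (15), this bounds the first two terms of (11). Then (16) gives (12). These bounds and (10) give $|\Omega_s|\le|B|+CsR^{d-1}$. The opposite bound follows from (15) and $\int|\nabla g_s|^2\le Et$. ∎

Put
$$K=k_{b_0}\le C(\log R)^{3/4},\qquad K_1=b_1^{d+2},$$
and let $A_1$ be the set $A$ for $b=b_1$. By (11) with $s=k_{b_1}$, the set $A_1\setminus A_1^\circ$ has at most $CR^{d-1}/\log^2R$ blocks. Hence $A_1$ belongs to a deterministic family $\mathcal A$. Using also (12), we have
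$$\log|\mathcal A|\le\frac{CR^{d-1}}{\log R},\qquad|\Omega_{K_1}\setminus\bar A_1|\le\frac{CR^{d-1}}{\log^4R}.\tag{17}$$

### The energy of the boundary layer

By (14), the first eigenvalue of $\Omega_K$ is at most $E(1+CK/R)$. By (11) and (T1), there is $z\in\mathbb Z^d$ with
$$|\Omega_K\triangle B(z,R)|\le CR^d\sqrt{K/R}.$$
There are at most $R^C$ possible values of $z$. Translate coordinates so that $z=0$. Since the sets $\Omega_s$ are nested, (11) gives
$$|\Omega_s\triangle B|\le R^{d-2/5}\qquad(K\le s\le h).\tag{18}$$

Fix a smooth vector field $\Xi$ with $|\Xi|\le a$, $|\operatorname{div}\Xi|\le C/R$, and $\Xi(x)=-ax/|x|$ for $|x|\ge R/2$. Put
$$\Phi=|\nabla f|^2-2\Xi\cdot\nabla f+\nu\ \ge\ |\nabla f-\Xi|^2 .$$

**Lemma 6.** For $K\le s\le h$,
$$\nu|\Omega_s|\ge\nu|B|+\sum Vf^2+\int_{f\le s}|\nabla f|^2+\int_{s<f\le h}\Phi-2as|\partial B|-CR^{d-9/8}.\tag{19}$$

*Proof.* By (11), the symmetric decreasing rearrangement of $g_h$ is supported in a ball of radius $R+O(h)$. By (14) and the Pólya–Szegő inequality, its Rayleigh quotient is at most $E(1+Ch/R)$. By the spectral gap, after normalisation it is within $C\sqrt{h/R}$ in $L^2$ of the first eigenfunction of that ball. Hence
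$$\int g_h\le\big(1+C\sqrt{h/R}\big)\int\phi .$$
Insert this in the first inequality of (14), and use (T1) and (4). We obtain
$$J(g_h)\ge Et+\nu|B|-2ah|\partial B|-Ch^{3/2}R^{d-3/2}.$$

Next, integration by parts and (18) give
$$\int_{s<f\le h}\Xi\cdot\nabla f=-\int_s^h\!\int_{\Omega_r}\operatorname{div}\Xi\,dx\,dr=a(h-s)|\partial B|+O(hR^{d-7/5}).$$

Finally,
$$Et\ge\mathcal E_V(f)=\sum Vf^2+\int_{f\le s}|\nabla f|^2+\int_{s<f\le h}(\Phi+2\Xi\cdot\nabla f)+J(g_h)-\nu|\Omega_s| .$$
Substitute the two preceding estimates and recall that $h=R^{1/4}$. ∎

Take $s=K$ and $s=3K$ in (19), and use (11). This gives
$$\int_{f\le3K}|\nabla f|^2+\int_{K<f\le h}|\nabla f-\Xi|^2\le CKR^{d-1}.\tag{20}$$

## 6. The upper bound: most of the boundary is flat

For each patch $\Theta$, pack its tile, dilated by $R$, with disjoint cubes $\square\subset\mathbb R^{d-1}$ of side $L$. Write $k\square$ for the concentric cube of side $kL$. Let $x^0\in R\Theta$ lie over the centre of $\square$, and define the *column*
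$$\mathcal C=\{x:y\in5\square,\ |x_d-x_d^0|\le R^{9/10}\}.$$
Columns have bounded overlap, and columns on different faces are disjoint. On $\mathcal C$ we have $|\Xi-\xi|\le C\delta$. Put
$$X=1+L^{1-d}\int_{\mathcal C}\big(|\nabla f|^21_{f\le3K}+|\nabla f-\Xi|^21_{K<f\le h}\big).$$
By (20),
$$\sum_{\mathcal C}XL^{d-1}\le CKR^{d-1}.\tag{21}$$

Call a column *good* if all of the following hold:

- $X\le M$;
- the edges in $\mathcal C$ contribute at most $MhL^{d-1}$ to $\mathcal E(f\wedge h)$;
- $|\mathcal C\cap(\Omega_s\triangle B)|\le MR^{3/5}L^{d-1}$ for $s=L$ and $s=3L$.

By (11), (18) and (21), all but a fraction $CK/M$ of the columns are good. Put
$$\varrho=|\nabla f|^21_{f\le3K}+|\nabla f-\xi|^21_{f>K}.$$
Both $|\nabla f|$ and $|\nabla f-\xi|$ are at most $\sqrt\varrho+a$.

**Lemma 7.** For each good column there is an affine function $\pi$ with gradient $\xi$ such that the set $D=\{y\in3\square,\ |\pi|<3L\}$ lies in $\mathcal C$ and has the following properties.

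1. The function $w=f-\pi$ has median $0$ on $D\cap\{\pi>L\}$.
2. $f<h$ on $D$.
3. $\int_D\varrho\le CXL^{d-1}$.

*Proof.* As the constant term of $\pi$ varies, the set $\{y\in3\square,\ L<\pi<3L\}$ moves vertically. The median of $f-\pi$ on it is unique and varies continuously, because $f$ is continuous and the set is connected.

The middle half of the column contains $cR^{9/10}/L$ disjoint such sets inside $B$, and as many outside $B$. By the third condition of goodness, $f>3L$ on most of one of the former, and $f\le L$ on most of one of the latter. The median is nonnegative in the first case and nonpositive in the second. So it vanishes in between, which proves 1.

By 1, some site near $D$ has $f\le3L$. If another site near $D$ had $f\ge h$, a path of length at most $CL$ between them would contribute at least $ch^2/L$ to $\mathcal E(f\wedge h)$. This exceeds $MhL^{d-1}$, which proves 2.

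Property 3 follows from 2, the definition of $X$, and $|\Xi-\xi|\le C\delta$. ∎

Let $D'=\{y\in2\square,\ |\pi|<2L\}$.

**Lemma 8.** In a good column the following hold.

(a) $|D\cap\{\pi>2T_0,\ f\le T_0\}|\le L^{d-1-\beta}$.

(b) Outside an exceptional set of $y\in3\square$ of measure at most $L^{d-2+3\beta}$, we have $|f-\pi_+|\le3T_0$ on the whole vertical segment of $D$ over $y$.

(c) For every measurable $F\subset D$, $\int_F|f-\pi_+|\le3T_0|F|+T_0^{d+1}$. On $D'$, $f\le C_4(\pi_++T_0)$.

(d) $f\le3K$ on $D'\cap\{\pi\le-CT_0\}$.

*Proof.* (a) On $D^+=D\cap\{\pi>2T_0\}$, let $\hat w=\max(w,-T_0)$. Where $w>-T_0$ we have $f>K$, so $|\nabla\hat w|^2\le\varrho$. By (T2) and Lemma 7,
$$\int_{D^+}|\hat w|^p\le CL^d(XL)^{p/2}\qquad(2\le p\le2+2/d).\tag{22}$$
On the set in (a), $\hat w=-T_0$. Its measure is therefore at most $CL^d(XL^{2\beta-1})^{1+1/d}\le L^{d-1-\beta}$.

(b) Parametrise each vertical segment by $s=\pi\in(-3L,3L)$, and put
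$$\gamma(y)=\int_{f>K}(\partial_sf-1)^2\,ds .$$
Call $y$ *regular* if $6L\gamma(y)\le T_0^2$ and $|w|<T_0$ at some $s_0\in(L,3L)$. We have $\int\gamma\le CXL^{d-1}$. With (22) for $p=2$, this shows that the other $y$ have measure at most $CXL^d/T_0^2\le L^{d-2+3\beta}$.

Fix a regular $y$. By Cauchy–Schwarz, $w$ oscillates by at most $T_0$ on each component of $\{s:f>K\}$. On the component containing $s_0$ we thus have $|w|\le2T_0$. That component must be of the form $(s_1,3L)$, with $f(s_1)=K$ and $|s_1-K|\le2T_0$.

Every other component lies to the left of $s_1$ and has $f=K$ at its right endpoint. Hence $f\le K+T_0$ for $s\le s_1$. This proves (b).

On each of these other components, $\int\partial_sf\le0$. Expanding the square in $\gamma$ shows that their total length is at most $\gamma(y)$. Including the exceptional segments, we obtain
$$|D\cap\{\pi<-2T_0,\ f>K\}|\le CL^{d-1+3\beta}.\tag{23}$$

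(c) We have $\int_D|\nabla f|^2\le CL^d$, and $f\le3L$ on a fixed proportion of $D$. By (T2), $\int_Df^2\le CL^{d+2}$. By Cauchy–Schwarz, the exceptional segments contribute at most $CL^{d+1/2+3\beta/2}\le T_0^{d+1}$ to $\int_D|f-\pi_+|$. With (b), this proves the integral bound.

The pointwise bound follows from (T3) with $r=T_0$, since $\Delta f\ge-Eh\ge-T_0^{-2}$ in $D$.

(d) The lattice function $g=(f-2K)_+$ also satisfies $\Delta g\ge-Eh$ in $D$. If $g(x)>0$, then $f>K$ on a neighbourhood of $x$ of volume $c$. By (23), in a cube of radius $T_0$ inside $D\cap\{\pi<-3T_0\}$, the proportion of sites with $g>0$ is at most $CL^{-1+(d+3)\beta}\le CL^{-3/4}$.

By (T3), at the centre $x$ of such a cube,
$$g(x)\le C+L^{-1/2}\max_{\text{cube}}g .$$
Iterate this $60d$ times, starting from $g\le h\le(L+1)^{25d}$. We get $g\le C\le K$ at all sites within bounded distance of $D'\cap\{\pi\le-CT_0\}$. ∎

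## 7. The upper bound: cutting the boundary into cells

Put $\eta=\varepsilon_R$. A *slab* is a set
$$P=\{x\in\mathbb Z^d:y\in\square',\ |\pi(x)|\le3T\},$$
where $\pi$ is affine with gradient $\xi_\Theta$, $T$ is an integer, and $\square'$ is a base of side $\ell=MT\in[\sqrt L,L/2]$. Put $\alpha(P)=\ell^{d-1}a/\xi_d$.

Enlarge $\square'$ concentrically to side $n=\ell+2\lceil3\eta\ell\rceil$. By (5), we can fix a cell $Q_P$ over the enlarged base such that
$$\log\mathbb Ee^{-H_{Q_P}}\le\tau_\Theta\,\alpha(Q_P)+1 .$$
We make this choice depend only on $\Theta$ and $\square'$. Define
$$Y_P=\inf_{Q,u}\Big\{G(u;P)+G_0(u;Q\setminus P)+\nu\,\#\{x\in Q\setminus P:u(x)>0\}\Big\}.$$
Here $Q$ runs over the vertical lattice translates of $Q_P$ that contain $P$, and $u$ is admissible for $Q$.

The variable $Y_P$ depends only on $V|_P$. Given $V|_P$ and a nearly optimal $u$, the potential vanishes on $\{u>0\}\cap(Q\setminus P)$ with probability $e^{-\nu\#\{x\in Q\setminus P:\,u(x)>0\}}$. On that event, $H_Q\le G(u;P)+G_0(u;Q\setminus P)$. Summing over the at most $CL$ translates gives
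$$\mathbb Ee^{-Y_P}\le CL\exp\big(\tau_\Theta\,\alpha(Q_P)\big).\tag{24}$$

**Lemma 9.** Each good column contains disjoint slabs, with bases in $\square$ and with $\bar P\subset D$, whose bases cover all but a fraction $1/M$ of $\square$. They satisfy
$$\sum_PY_P\le\sum_P\Gamma_P+C\big(\eta+X(\log R)^{-19/24}\big)L^{d-1},\tag{25}$$
where
$$\Gamma_P=\sum_PVf^2+\int_{\bar P}\big(|\nabla f|^2-2\xi\cdot\nabla f\,1_{f>K_1}\big)-2aK_1\alpha(P).$$

*Proof.* Call an error *acceptable* if its sum over the slabs is bounded by the last term in (25).

**Step 1: choice of scale and grid.** By Lemma 8(a),(d) and Lemma 7,
$$\int_{D'\cap\{\pi<-CT_0\}}|\nabla f|^2+\int_{D'\cap\{\pi>2T_0\}}|\nabla w|^2\le CXL^{d-1}.$$
Consider the values $T=\lceil L^{1-\beta/2}\rceil M^{2i}$, $i\ge0$, for which $\ell=MT\le L^{1-\beta/4}$. There are at least $c(\log R)^{7/8}$ of them, and the zones $\{T<|\pi|<2\ell\}$ are disjoint. So one of them satisfies
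$$\int_{D'\cap\{-2\ell<\pi<-T\}}|\nabla f|^2+\int_{D'\cap\{T<\pi<2\ell\}}|\nabla w|^2\le CX(\log R)^{-7/8}L^{d-1}.\tag{26}$$
Even after multiplication by $\eta^{-2}$, the right side is acceptable. Note that $T_0=o(T)$.

Put $j_*=\lceil(3C_4+4)T/\xi_d\rceil$. Tile $\mathbb Z^{d-1}$ by bases of side $\ell$. The *frame* is the set of $x\in D$ for which $y$ lies within sup-distance $j_*+4$ of the boundary of a base. By averaging over translations, choose the tiling so that
$$\int_{\text{frame}}\varrho\le CXL^{d-1}/M.\tag{27}$$
Keep the bases contained in $\square$, and form their slabs using $\pi$ and $T$. These bases cover all but a fraction $C\ell/L\le1/M$ of $\square$. Fix one such slab $P$, with base $\square'$.

**Step 2: cutting off on the outer side.** Define $f_1=\zeta(\pi)f$ at sites. Here $\zeta=0$ below $-2T$, $\zeta=1$ above $-3T/2$, and $\zeta$ is linear in between. We claim that
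$$G(f_1;P)\le\Gamma_P+\text{an acceptable error}.\tag{28}$$

On the simplices in $D'$ where $f_1\ne f$, we have $\pi<-T$ and, by Lemma 8(d), $f\le3K$. There $|\nabla f_1|^2\le2|\nabla f|^2+CK^2/T^2$. By (26), the increase in Dirichlet energy is acceptable. The potential term does not increase, and $(f_1-K_1)_+=(f-K_1)_+$ on $\bar P$.

It remains to show that, up to an acceptable error,
$$\int_{\bar P}\xi\cdot\nabla(f_1\wedge K_1)\ge aK_1\alpha(P).$$
Apply the divergence theorem on $P^*=\{y\in\overline{\square'},\ |\pi|<4T\}$.

- On the face $\pi=-4T$, we have $f_1=0$.
- On the face $\pi=4T$, we have $f_1\wedge K_1=K_1$ except over the exceptional set of Lemma 8(b). This face gives $aK_1\alpha(P)$, up to a total error $CK_1L^{d-2+3\beta}$ over all slabs.
- The lateral faces give $O(K_1T\ell^{d-2})=O(K_1\ell^{d-1}/M)$.

In $P^*\setminus\bar P$, the integrand is supported in the set of Lemma 8(a), and is at most $a(\sqrt\varrho+a)$ in absolute value. By Cauchy–Schwarz, its total contribution is $O(\sqrt X\,L^{d-1-\beta/2})$. All these errors are acceptable, so (28) holds.

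**Step 3: an admissible extension.** Let $F=\{y\in3\overline{\square'},\ T<\pi<2\ell\}\subset D'$. These sets have bounded overlap as $P$ varies. By Lemma 8(c), the mean of $w$ on $F$ is $O(T_0)$.

Choose $\sigma$ within $\xi_d$ of this mean, so that the cell $Q$ of $\pi+\sigma$ over the enlarged base is a vertical lattice translate of $Q_P$. Then $|\sigma|\le CT_0$ and $P\subset Q$. By (T2),
$$\int_F(w-\sigma)^2\le C\ell^2\int_F|\nabla w|^2+C\ell^d.\tag{29}$$

For a site $x=(y,x_d)$, put
$$j(y)=\min\{(\operatorname{dist}_\infty(y,\square')-1)_+,\ j_*\},\qquad\hat x=x+j(y)e_d .$$
The map $x\mapsto\hat x$ is injective, and it sends $N(x)$ into $N^*(\hat x):=\hat x+[-2,2]^d$.

Choose a cutoff $0\le\chi\le1$ with Lipschitz constant $C/(\eta\ell)$ such that:

- $\chi=1$ when $\operatorname{dist}_\infty(y,\square')\le\eta\ell$ and $|\pi|\le\ell/4$;
- $\chi=0$ when $\operatorname{dist}_\infty(y,\square')\ge2\eta\ell$ or $|\pi|\ge\ell/2$.

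Define at sites
$$v(x)=\chi(x)\big(f_1(\hat x)-j(y)\xi_d\big)+(1-\chi(x))\big(\pi(x)+\sigma\big),\qquad u=v_+ .$$
The purpose of the shear is to replace the rough zero level of $f$ by a higher level, where (26) applies.

The function $u$ is admissible for $Q$. It equals $f_1$ on $N(x)$ for each $x\in P$, so $G(u;P)=G(f_1;P)$. By (28), it suffices to show that
$$\sum_{x\in Q\setminus P}\big(G_0(u;\{x\})+\nu1_{u(x)>0}\big)\tag{30}$$
is bounded above by an acceptable error.

**Step 4: reduction to oscillations.** Let $o(x)$ be the oscillation of $v-\pi$ on $N(x)$. Call $x$ *active* if $v>0$ somewhere on $N(x)$. Call an active site *mixed* if also $v<0$ somewhere on $N(x)$.

An inactive site contributes $0$ to (30). At an active site that is not mixed, $u=v$ on $N(x)$. Its contribution is therefore at most $\int_{\overline{\{x\}}}|\nabla(v-\pi)|^2\le Co(x)^2$. A mixed site contributes at most $C(1+o(x)^2)$.

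No site of $Q\setminus P$ over $\square'$ is mixed. Indeed, $v\ge0$ on $N(x)$ if $\pi(x)>3T$, and $v\le0$ on $N(x)$ if $\pi(x)<-3T$.

There are $O(\eta\ell^{d-1})$ other vertical lines in $Q$. Call an active site *rough* if $o(x)>\xi_d/2$. If $x$ is active and not rough, the maximum of $v$ on $N(x)$ is attained on its top face. Hence $x+e_d$ is active, and $v(x+e_d)\ge v(x)+\xi_d/2$. Also, a mixed site that is not rough has $|v(x)|\le C$.

It follows that a vertical interval without rough sites contains at most $C$ mixed sites. Therefore (30) is at most
$$C\eta\ell^{d-1}+C\sum_{x\in Q\setminus P\text{ active}}o(x)^2 .$$
The first term is acceptable.

**Step 5: the sum over active sites.** We use that all norms on the piecewise affine functions on $N^*(\hat x)$ are equivalent. Note that
$$v-\pi=\sigma+\chi\cdot\big((f_1-\pi)(\hat x)-\sigma\big).$$

*Sites with $\pi(\hat x)\ge2T$.* Here $N^*(\hat x)\subset F$, and $f_1=f$ on it. So
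$$o(x)^2\le C\int_{N^*(\hat x)}\big(|\nabla w|^2+(\eta\ell)^{-2}(w-\sigma)^2\big).$$
By (29), these sites contribute at most $C\eta^{-2}\big(\int_F|\nabla w|^2+\ell^{d-2}\big)$. This is acceptable by (26).

*Active sites with $\pi(\hat x)<2T$.* By Step 4, $y\notin\square'$. We also have $\pi(\hat x)\ge-3T$, since otherwise both terms defining $v$ are nonpositive on $N(x)$.

Moreover, $\operatorname{dist}_\infty(y,\square')\le j_*+1$. Otherwise $j=j_*$ on $N(x)$. For $x'\in N(x)$, Lemma 8(c) would then give $f_1(\hat x')\le3C_4T<j_*\xi_d$, and we would also have $\pi(x')+\sigma<0$. So $x$ would be inactive.

Hence $|\pi(x)|\le CT$, $\chi=1$ on $N(x)$, and $N^*(\hat x)$ lies in the frame. Thus $o(x)$ is at most the oscillation of $f_1-\pi$ on $N^*(\hat x)$, and
$$o(x)^2\le C+C\int_{N^*(\hat x)}\varrho .\tag{31}$$
The sum of the integrals in (31) is acceptable by (27).

The number of these sites with $j(y)\xi_d\le5K$ is $O(KT\ell^{d-2})=O(K\ell^{d-1}/M)$, which is acceptable. For the others, we show that the additive constant in (31) can be dropped.

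If $j(y)\xi_d>5K$, activity gives a site of $N^*(\hat x)$ with $f_1>4K$. By Lemma 8(d), $\pi(\hat x)\ge-CT_0$, so $f_1=f$ on $N^*(\hat x)$. There are two cases.

- If $f>K$ throughout $N^*(\hat x)$, then $|\nabla w|^2\le\varrho$ there. Hence $o(x)^2\le C\int_{N^*(\hat x)}\varrho$.
- Otherwise $f$ oscillates by at least $3K$ on $N^*(\hat x)$. Since $K$ is large, this forces $\int_{N^*(\hat x)}\varrho\ge1$, which absorbs the constant.

This bounds (30) by an acceptable error and proves the lemma. ∎

## 8. Proof of Proposition 4

Collect the slabs from all good columns, and let $U$ be their union. They are disjoint. Their areas satisfy
$$\sum_{P\text{ of patch }\Theta}\alpha(P)\le\alpha(\Theta)R^{d-1},\qquad\sum_P\alpha(P)\ge|\partial B|-CKR^{d-1}/M.\tag{32}$$

Apply (19) with $s=K_1$. By (17), its left side is at most
$$\nu|A_1\setminus U|+\nu|\Omega_{K_1}\cap\bar U|+C\eta R^{d-1}.$$
On its right side, discard the nonnegative contributions from outside the slabs.

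Recall that $f<h$ on $\bar U$. The term $\nu$ in $\Phi$ therefore cancels $\nu|\Omega_{K_1}\cap\bar U|$. Replacing $\Xi$ by $\xi$ costs at most $C\delta\int_D|\nabla f|\le C\delta L^d$ per column. By (32), replacing $2aK_1|\partial B|$ by $2aK_1\sum_P\alpha(P)$ costs at most $CK_1KR^{d-1}/M$. We obtain
$$\nu|A_1\setminus U|\ge\nu|B|+\sum_P\Gamma_P-C\eta R^{d-1}.$$

Now use (25), (21) and the bound $K(\log R)^{-19/24}\le C\eta$. They give
$$V=0\text{ on }A_1\setminus U,\qquad\sum_PY_P\le\nu|A_1\setminus U|-\nu|B|+C\eta R^{d-1}.\tag{33}$$

Fix deterministic values of $z$, of $A_1\in\mathcal A$, and of a family of disjoint slabs satisfying (32). The variables $Y_P$ and $V|_{A_1\setminus U}$ are independent. By the exponential Markov inequality, (33) has probability at most
$$e^{-\nu|B|+C\eta R^{d-1}}\prod_P\mathbb Ee^{-Y_P}.\tag{34}$$

There are at most $CR^{d-1}/\sqrt L$ slabs. Each is specified by its patch, its base, and two of its sites at which $\xi\cdot x$ is minimal and maximal. This gives at most $R^C$ choices per slab. With (17), the total number of choices is at most $\exp(CR^{d-1}/\log R)$. The product of the factors $CL$ in (24) obeys the same bound.

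Finally, $\alpha(P)\le\alpha(Q_P)\le(1+C\eta)\alpha(P)$. Write $\tau_\Theta=(\tau_\Theta+C)-C$, with $\tau_\Theta+C\ge0$. Apply the first part of (32) to the first term and the second part to the second term. This gives
$$\sum_P\tau_\Theta\,\alpha(Q_P)\le\big(\kappa_R+C\eta(1+|\kappa_R|)\big)R^{d-1}.$$
Insert (24) in (34) and sum over all choices. This proves Proposition 4, and hence (1). ∎

## 9. Proof of Theorem 2 and of (2)

Let $R=R_t$, $E=\mu R^{-2}$ and $m=t^2$. We first show that
$$\log\mathbb Ee^{-t\lambda_m}\le-I(t)+(\kappa+C\varepsilon_R)R^{d-1}.\tag{35}$$
Write
$$\mathbb Ee^{-t\lambda_m}=\int_0^\infty te^{-tE'}\,\mathbb P(\lambda_m\le E')\,dE',$$
and substitute $E'=\mu r^{-2}$. By (1) and monotonicity, the range $r\notin[R/C,CR]$ contributes at most $e^{-2I(t)}$ if $C$ is large. In the remaining range, apply (1) together with
$$\mu tr^{-2}+\nu\omega_dr^d\ge I(t)+cR^{d-2}(r-R)^2,$$
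$$\kappa r^{d-1}\le\kappa R^{d-1}+CR^{d-2}|r-R| .$$
This proves (35).

**(a) and (b).** We have
$$\frac{e^{-tE}\,\mathbb P(\lambda_{2R}\le E)}{(4R+3)^d}\le e^{-tE}\mathcal N(E)\le\mathcal Z(t)\le|\Lambda_m|^{1/2}\,\mathbb Ee^{-t\lambda_m}+e^{-t}.$$
The first inequality follows from the min–max principle, using disjoint non-adjacent translates of $\Lambda_{2R}$. The second follows from $\int e^{-tE'}d\mathcal N(E')=\mathbb Ee^{t(\Delta-V)}(0,0)$. The third follows from the Feynman–Kac formula, since the walk leaves $\Lambda_m$ by time $t$ with probability at most $e^{-t}$.

By (1) and (35), the two ends of the chain agree to the stated precision.

**(c)** For $V\in\{0,\infty\}$, $\mathbf Ee^{-\nu|\mathcal R_N|}$ is the averaged probability that the walk avoids all obstacles up to time $N$. The killed transition matrix in $\Lambda_m$ is symmetric and nonnegative, so its norm is at most $e^{-\lambda_m/2d}$. Since $m\ge N$, the upper bound follows from (35).

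For even $N$, translation invariance and the trace of the $N$-th power of the killed matrix in $\Lambda_{2R}$ give
$$\mathbf Ee^{-\nu|\mathcal R_N|}\ge|\Lambda_{2R}|^{-1}(1-E/2d)^N\,\mathbb P(\lambda_{2R}\le E).$$
Since $NE^2=O(R^{d-2})$, the lower bound follows from (1). Odd $N$ follow by monotonicity.

**(d)** Let $r_m=(d\log m/(\nu\omega_d))^{1/d}$ and $r=r_m+\kappa/(d\nu\omega_d)+s$, with $s\ne0$ fixed. By (1), a box of radius $k=r_m^2$ has an eigenvalue at most $\mu r^{-2}$ with probability
$$m^{-d}\exp\big(-(d\nu\omega_ds+o(1))r_m^{d-1}\big).$$

For $s<0$, use $c(m/k)^d$ disjoint such boxes in $\Lambda_m$. By independence, $\mathbb P(\lambda_m>\mu r^{-2})$ is summable along $m=2^i$.

For $s>0$, the standard IMS localisation formula bounds $\lambda_m$ below by the least eigenvalue of the boxes $x+\Lambda_k$, $x\in\Lambda_{2m}$, minus $Ck^{-2}$. By a union bound, $\mathbb P(\lambda_m\le\mu r^{-2}-Ck^{-2})$ is summable along $m=2^i$. The correction $Ck^{-2}$ changes $r$ by $O(1/r_m)$.

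Now apply Borel–Cantelli. Monotonicity of $\lambda_m$ and $r_{2m}-r_m\to0$ give (d).

**Proof of (2).** For $z\in[0,1]^d$, let $u_z$ be the restriction of $\phi(\cdot+z)$ to $\mathbb Z^d$. Uniformly in $z$, we have $\sum u_z^2=t(1+O(1/R))$ and $\mathcal E(u_z)=Et+O(R^{d-1})$. Requiring $V=0$ on the support of $u_z$ gives
$$-\log\mathbb Ee^{-t\lambda_m}\le\nu\,\#\{u_z>0\}+Et+\mathcal E(u_z)-E\sum u_z^2+O(R^{d-2}).$$
Average over $z$. Since $\int|\nabla\phi|^2=Et$, the right side becomes
$$I(t)-\sum_{i=1}^d\int_{\mathbb R^d}\operatorname{Var}\big(\partial_i\phi(x+se_i)\big)\,dx+O(R^{d-2}),$$
where the variance is over $s$ uniform in $[0,1]$.

At $R\theta\in\partial B$, the derivative $\partial_i\phi$ jumps by $a|\theta_i|$. A segment $[x,x+e_i]$ crossing the sphere there at parameter $r\in[0,1]$ has variance $r(1-r)\nu\theta_i^2+o(1)$. The corresponding volume element is $R^{d-1}|\theta_i|\,dr\,d\theta$. The sum of the integrals is therefore at least
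$$\Big(\frac\nu6\int_{S^{d-1}}\sum_i|\theta_i|^3\,d\theta-o(1)\Big)R^{d-1}.$$
Comparison with (35) proves (2). ∎

## References

[A] P. Antal, Enlargement of obstacles for the simple random walk, *Ann. Probab.* 23 (1995).

[B] E. Bolthausen, Localization of a two-dimensional random walk with an attractive path interaction, *Ann. Probab.* 22 (1994).

[BC] N. Berestycki and R. Cerf, The random walk penalised by its range in dimensions $d\ge3$, arXiv:1811.04700.

[BDV] L. Brasco, G. De Philippis and B. Velichkov, Faber–Krahn inequalities in sharp quantitative form, *Duke Math. J.* 164 (2015).

[BK] M. Biskup and W. König, Long-time tails in the parabolic Anderson model with bounded potential, *Ann. Probab.* 29 (2001).

[DFSX1] J. Ding, R. Fukushima, R. Sun and C. Xu, Geometry of the random walk range conditioned on survival among Bernoulli obstacles, arXiv:1806.08319.

[DFSX2] J. Ding, R. Fukushima, R. Sun and C. Xu, Biased random walk conditioned on survival among Bernoulli obstacles: subcritical phase, arXiv:1904.07433.

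[DV] M. D. Donsker and S. R. S. Varadhan, On the number of distinct sites visited by a random walk, *Comm. Pure Appl. Math.* 32 (1979).

[L] T. C. Lubensky, Fluctuations in random walks with random traps, *Phys. Rev. A* 30 (1984).

[LL] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[N] Th. M. Nieuwenhuizen, Trapping and Lifshitz tails in random media, self-attracting polymers, and the number of distinct sites visited, *Phys. Rev. Lett.* 62 (1989).

[S] A.-S. Sznitman, *Brownian Motion, Obstacles and Random Media*, Springer, 1998.
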